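\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\x}{\mathbf x}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Compactness of self-shrinkers in $\R^3$ with fixed genus and fixed ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The properly embedded self-shrinkers in $\R^3$ with a given genus and given numbers of conical and cylindrical ends form a compact space. No entropy bound is assumed. In particular, the diameter of a closed self-shrinker is bounded in terms of its genus. We also show that the entropy takes finitely many values in each genus.
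\end{abstract}
\maketitle

\section{Introduction}
A \emph{self-shrinker} is a surface $\Sigma\subset\R^3$ whose mean curvature $H$, position $\x$ and unit normal $\nu$ are related by
\[H=\tfrac12\langle \x,\nu\rangle .\]
In this paper self-shrinkers are smooth, connected, properly embedded and without boundary. They are the critical points of the Gaussian area $F(\Sigma)=\int_\Sigma e^{-|\x|^2/4}$, and their \emph{entropy} is $\lambda=F/4\pi$. They arise as blow-ups of mean curvature flow \cite{Hui}.

In genus zero there are only the plane, the sphere and the cylinder \cite{Bre}. In higher genus there are many examples, closed \cite{Ang} and noncompact \cite{KKM}, with any number of ends \cite{SZ}. L.~Wang \cite{Wan} showed that an end of finite topology is \emph{conical} or \emph{cylindrical}: it is asymptotic to a regular cone or to a round cylinder.

Let $\mc M(g)$ be the space of self-shrinkers of genus $g$, with the $C^\infty_{loc}$ topology. Colding--Minicozzi \cite{CM2} proved smooth compactness under bounds on genus and entropy, and Sun--Wang \cite{SW} proved that no genus is lost in the limit. Their theorem still lets the topology change. By \cite[Theorem 3.1]{SW}, a cylindrical end of the limit might come from longer and longer capped tubes, or from thinner and thinner cones. We show that neither occurs.

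\begin{theorem}\label{main}
Every sequence in $\mc M(g)$ has a subsequence $\Sigma_i$ converging in $C^\infty_{loc}$ to some $\Sigma\in\mc M(g)$, such that for all large $i$:
\begin{enumerate}
\item $\Sigma_i$ and $\Sigma$ have the same number of conical ends and the same number of cylindrical ends, and hence are diffeomorphic;
\item $\lambda(\Sigma_i)=\lambda(\Sigma)$.
\end{enumerate}
The links of the asymptotic cones converge smoothly, and the axes of the cylindrical ends converge.
\end{theorem}

Thus the space $\mc M(g,n_1,n_2)$ of self-shrinkers of genus $g$ with $n_1$ conical and $n_2$ cylindrical ends is compact. The case $n_1=n_2=0$ reads as follows.

\begin{corollary}\label{cor:diam}
A closed self-shrinker of genus $g$ has diameter at most $D(g)$. The closed self-shrinkers of genus $g$ form a compact space in the $C^\infty$ topology.
\end{corollary}

This removes the diameter hypothesis from the compactness theorems of Colding--Minicozzi \cite[Corollary 8.2]{CM1} and Ding--Xin \cite[Theorem 1.4]{DX}. Under rotational symmetry, see \cite{Mra,MMM}. The bound $|A|\le C(\Lambda,g)(1+|\x|)$ of \cite{SW}, for entropy at most $\Lambda$, also improves.

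\begin{corollary}\label{cor:A}
Every $\Sigma\in\mc M(g)$ satisfies $\sup_\Sigma|A|\le C(g)$.
\end{corollary}

\begin{corollary}\label{cor:finite}
The space $\mc M(g)$ has finitely many connected components. On each of them the entropy and the numbers of conical and cylindrical ends are constant.
\end{corollary}

Ilmanen \cite{Ilm} conjectured that only the cylinder has a cylindrical end. Part (1) of Theorem \ref{main} would follow from that conjecture. We prove it unconditionally, but we do not settle the conjecture, and the constants $D(g)$ and $C(g)$ are not effective.

\medskip
Two ingredients come from elsewhere. First, the entropy hypothesis is removed by inserting the eigenvalue estimate of Brendle--Tsiamis \cite{BT} into the argument of Yang--Yau \cite{YY}, as Ding--Xin \cite{DX} did for closed surfaces. This step is short and we claim no novelty for it.

Second, the closest earlier work is the OpenAI preprint \cite{OAI} on uniqueness of tangent flows. Its central stationary statement is that no \emph{formal} curve of self-shrinkers opens a cylindrical end. Proposition \ref{prop:arc} below is that statement in another normalization. The scheme of its proof (complex contours on the two sides of the tip, and a Stokes jump for the translator equation) is in \cite{OAI}, as is the use of the real Nullstellensatz and Artin approximation afterwards. Our contribution is the exact rigidity of the ends of actual self-shrinkers and the resulting description of $\mc M(g)$, which to our knowledge have not been stated before. We give a full proof in our own parametrization and use no result of \cite{OAI}. Part (2) of Theorem \ref{main} is a statement of \L ojasiewicz type; for the related gradient inequalities see \cite{Sch,CS,OAI}.

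\medskip
\paragraph{\it Outline of the proof}
Cut the limit $\Sigma$ into a compact core and its ends. A conical end depends analytically on its boundary curve. A perturbation of a cylindrical end has radius about $\sqrt{2(1-\eps|\x|^2)}$, where the number $\eps$, the \emph{opening}, is read off from the boundary curve. It closes up if $\eps>0$ and becomes a cone if $\eps<0$. We must show that the openings of $\Sigma_i$ vanish.

Matching the core with the ends gives finitely many equations, which are formal power series in the openings. If the openings of $\Sigma_i$ do not vanish, these equations have a real formal curve of solutions with $\eps\not\equiv0$. Along this curve the Gaussian area is constant up to a very small error. On the other hand, for $\eps>0$ the end can be continued past its tip through either complex half-plane. The two continuations have areas differing by about $e^{-1/(4\eps)}$, because the expansion of the bowl soliton at infinity diverges. This difference exceeds the error.

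Section \ref{sec:pre} collects preliminaries. In Section \ref{sec:main} we state a local theorem and deduce the results above. Sections \ref{sec:cone} and \ref{sec:cyl} treat the two kinds of ends, and Section \ref{sec:match} proves the local theorem. Appendix \ref{app:bowl} concerns the translator equation, and Appendix \ref{app:series} contains three elementary lemmas.

\section{Preliminaries}\label{sec:pre}
\subsection{Entropy and ends}
Self-shrinkers have finite entropy \cite{DX}. Write $\lambda_1$ for the entropy of the cylinder. We use the following results from \cite{Wan} and \cite[Theorems 1.1 and A.1, Lemma A.2, Proposition 2.7]{SW}.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item Each $\Sigma\in\mc M(g)$ has finitely many ends, all conical or cylindrical. Their links are disjoint smooth simple closed curves and points in $S^2$. If $\mathbf y$ lies on one of the curves, the flow $\sqrt{-t}\,\Sigma$ has Gaussian density $1$ at $(\mathbf y,0)$.
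\item A sequence in $\mc M(g)$ with bounded entropy subconverges smoothly, with multiplicity one, to an element of $\mc M(g)$.
\item If $\Sigma_i$ is such a convergent sequence and $|\mathbf p_i|\to\infty$, then every limit of the area measures of $\Sigma_i-\mathbf p_i$ has Gaussian area at most $4\pi\lambda_1$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:entropy}
Every $\Sigma\in\mc M(g)$ satisfies $\lambda(\Sigma)\le8(g+1)$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.1]{BT}, $\int|\nabla f|^2e^{-|\x|^2/4}\ge\frac14\int f^2e^{-|\x|^2/4}$ whenever both sides are finite and $\int fe^{-|\x|^2/4}=0$. Having finite topology, $\Sigma$ embeds conformally in a closed Riemann surface of genus $g$. That surface has a nonconstant holomorphic map $f$ to $S^2$ of degree at most $g+1$. By Hersch's lemma we may compose $f$ with a M\"obius map so that its three components have weighted mean zero. Then $\frac14F(\Sigma)\le\int_\Sigma|\nabla f|^2\le8\pi(g+1)$.
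\end{proof}

\subsection{The equation in polar form}
Write a surface as $\x=r\gamma(r,\theta)$, where $\gamma(r,\cdot)$ is a closed curve in $S^2$. Let $n$ be its unit normal in $S^2$, $d\ell$ its length element, and $k_\gamma$ its geodesic curvature, positive for a small circle with outward $n$. Define the \emph{slope} $w=r\langle\gamma_r,n\rangle$. Up to orientation, $w=-\langle\x,\nu\rangle/|\x^\top|$. We have
\[F=\iint e^{-r^2/4}\,r\sqrt{1+w^2}\,d\ell\,dr .\]
If $D_r$ is the derivative along the orthogonal trajectories of the curves, the Euler--Lagrange equation is
\begin{equation}\label{eq:polar}
\frac{rD_rw}{1+w^2}+\Big(2-\frac{r^2}2\Big)w=k_\gamma .
\end{equation}
For a family of solutions bounded by curves on spheres about the origin, the first variation is $dF=\alpha_{\rm outer}-\alpha_{\rm inner}$, where
\begin{equation}\label{eq:alpha}
\alpha=e^{-r^2/4}\,r\int\frac{dr+rw\langle d\gamma,n\rangle}{\sqrt{1+w^2}}\,d\ell .
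\end{equation}
These formulas rest on identities between analytic functions of jets and on integration by parts. They therefore hold for complex valued maps, with the bilinear inner product and with square roots continued from the real case. We always write $x=r^{-2}$.

\subsection{A linear estimate}
Let $\Gamma\subset\C$ be a smooth arc from $\tau_0$ to $T$, and let a prime denote $d/d\tau$ along $\Gamma$. Let $a$ be a nowhere vanishing $C^1$ function on $\Gamma$ with $|a|+|a'|\le\delta$ and
\begin{equation}\label{eq:angle}
|\arg d\tau|\le\tfrac\pi2-\tfrac1{200},\qquad|\arg(d\tau/a)|\le\tfrac\pi2-\tfrac1{200}.
\end{equation}
A \emph{weight} is a positive function $\omega$ with
\[-\tfrac74\Re d\tau\le d\log\omega\le\tfrac{19}{20}\Re(d\tau/a),\]
or a function uniformly comparable to such a one. Sums of weights are weights.

\begin{lemma}\label{lem:ode}
Let $\Lambda\ge2$ and $Q=\frac12(1+\sqrt{1+4a\Lambda})$. If $\delta$ is small, the problem
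\[au''-u'-\Lambda u=f,\qquad u(\tau_0)=y,\qquad (Qu'+\Lambda u)(T)=\zeta\]
has a unique solution. With an absolute constant $C_0$,
\begin{gather}
\sup\frac{\Lambda|u|+(1+|a\Lambda|^{1/2})|u'|+|au''|}{\omega}\le C_0\Big(\sup\frac{|f|}\omega+\frac{\Lambda|y|}{\omega(\tau_0)}+\frac{|\zeta|}{\omega(T)}\Big),\notag\\
|(Qu'+\Lambda u)(\tau_0)|\le C_0(\sup|f|+|\zeta|+\delta\Lambda|y|).\label{eq:P}
\end{gather}
The solution of $aV'-V=f$, $V(T)=\zeta$ obeys the analogous bound for $|V|+|aV'|$, even if $\frac74$ is replaced by $2$ in the definition of a weight.
\end{lemma}
\begin{proof}
We have $Q^2-Q=a\Lambda$ and $|Q|\asymp|2Q-1|\asymp1+|a\Lambda|^{1/2}$. With $P=Qu'+\Lambda u$, the equation becomes
\[P'=\frac Qa\Big(P+f+a'\frac{Q-1}{2Q-1}u'\Big),\qquad(\Lambda u)'=\frac\Lambda Q(P-\Lambda u).\]
Since $\arg Q$ lies between $0$ and $\frac12\arg a$, both $Q\,d\tau/a$ and $\Lambda\,d\tau/Q$ satisfy the angle bound in \eqref{eq:angle}. As $Q/a=1/a+\Lambda/Q$, we get $\Re(Q\,d\tau/a)\ge\Re(d\tau/a)$. Also $\Re(\Lambda\,d\tau/Q)\ge\frac{15}8\Re d\tau$: this is clear if $|\Lambda/Q|$ is large, and otherwise $\Lambda$ is bounded and $Q=1+O(\delta)$.

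Integrate the first equation from $T$ and the second from $\tau_0$. By the inequalities just noted, both integral operators are uniformly bounded for the norm $\sup|\cdot|/\omega$. The term containing $a'$ is $O(\delta)(|P|+\Lambda|u|)$, so the system is solved by iteration and the estimates follow. For $V$, use the first equation alone with $Q=1$.
\end{proof}

For a function $f$ on $\Gamma\times S^1$ with continuous Fourier coefficients $f_m(\tau)$, put
\[\|f\|^2=\sum_m(1+|m|)^3\sup_\Gamma|f_m|^2 .\]
Then $\|f_1f_2\|\le C_0\|f_1\|\|f_2\|$, as for $H^{3/2}(S^1)$. So convergent power series act holomorphically on small balls. We write $|\cdot|_s$ for the norm of $H^s(S^1)$.

\section{Main results}\label{sec:main}
The results of the introduction come from the following local statement.

\begin{theorem}\label{thm:local}
Suppose $\Sigma_i\to\Sigma$ in $\mc M(g)$. Then the conclusions of Theorem \ref{main} hold, and $\limsup_i\sup_{\Sigma_i}|A|<\infty$. Moreover, a neighborhood of $\Sigma$ in $\mc M(g)$ is homeomorphic to a real analytic set.
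\end{theorem}

The proof occupies Sections \ref{sec:cone}--\ref{sec:match}.

\begin{proof}[Proof of Theorem \ref{main} and its corollaries]
By Proposition \ref{prop:entropy} and Theorem \ref{thm:known}(2), $\mc M(g)$ is compact. So Theorem \ref{thm:local} gives Theorem \ref{main} and Corollary \ref{cor:A}. If the $\Sigma_i$ are closed, the limit $\Sigma$ has no ends. Being connected, $\Sigma_i$ is then a small graph over $\Sigma$ for large $i$. This proves Corollary \ref{cor:diam}. Real analytic sets are locally connected, and a compact locally connected space has finitely many components. The entropy and the numbers of ends are locally constant by Theorem \ref{thm:local}, so Corollary \ref{cor:finite} follows.
\end{proof}

From now on we fix a sequence $\Sigma_i\to\Sigma$ in $\mc M(g)$.

\section{Asymptotic to a cone}\label{sec:cone}
Consider a conical end of $\Sigma$. Let $\gamma_\infty$ be its link, with arclength $\theta\in\R/L\mathbb Z$ and normal $n_\infty$. We describe nearby ends by $\gamma=\gamma_\infty\cos u+n_\infty\sin u$, where $u=u(x,\theta)$ and $0<x\le x_0$. With $Y=\langle\gamma_x,n\rangle$ we have $w=-2xY$, and \eqref{eq:polar} becomes
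\begin{equation}\label{eq:cone}
Y-k_\gamma+\frac{4x^2(D_xY-4xY^3)}{1+4x^2Y^2}=0.
\end{equation}

\begin{lemma}\label{lem:coneconv}
For small $x_0$, the end is given by a function $u_*\in C^\infty([0,x_0]\times S^1)$ with $u_*(0,\cdot)=0$. For large $i$, $\Sigma_i$ has a conical end given by a function $u_i$, and $u_i\to u_*$ in $C^\infty([0,x_0]\times S^1)$.
\end{lemma}
\begin{proof}
Let $\mathbf y\in\gamma_\infty$. By Theorem \ref{thm:known}(1) and the convergence, the flows $\sqrt{-t}\,\Sigma_i$ have Gaussian density ratios close to $1$, at a fixed small scale, at all points near $(\mathbf y,0)$. White's regularity theorem \cite{Whi} bounds their curvature and all its derivatives near $\mathbf y$, uniformly in $i$ and up to $t=0$. The flows converge smoothly at each negative time, so they converge smoothly up to $t=0$. It remains to intersect $\sqrt x\,\Sigma_i$ with $S^2$.
\end{proof}

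Put $\tau=-x$ and $a=4x^2$, and measure $u$ by the norm of
\[Ju=(u,u_\theta,u_{\theta\theta},u_\tau,\sqrt a\,u_{\tau\theta},au_{\tau\tau}).\]

\begin{proposition}\label{prop:cone}
Let $x_0$ be small. For complex $y\in H^{7/2}$ near $y_*=u_*(x_0,\cdot)$, equation \eqref{eq:cone} has a unique solution near $u_*$ with $u(x_0,\cdot)=y$. Its Gaussian area $W(y)$ and its boundary slope $N(y)\in H^{5/2}$ are holomorphic in $y$. The linearization at $y_*$ satisfies, on the boundary,
\begin{equation}\label{eq:dtn}
\sqrt a\,\dot u_\tau=-|\partial_\theta|\dot y+S\dot y,
\end{equation}
where $S:H^{7/2}\to H^{5/2}$ is the sum of a compact operator and one of small norm.
\end{proposition}
\begin{proof}
The left side of \eqref{eq:cone} is analytic in $Ju$, with coefficients smooth in $(x,\theta)$. Its linearization at $u_*$ is
\[a\dot u_{\tau\tau}-\dot u_\tau+\dot u_{\theta\theta}-2\dot u+c(\theta)\dot u+O(x_0)J\dot u,\]
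with $c$ smooth. Apply Lemma \ref{lem:ode} to each mode, with $\Lambda=2+(2\pi m/L)^2$ and $\omega=1$. Since $\int^0d\tau/a=\infty$, boundedness takes the place of the terminal condition. Also $\|\dot u-\dot y\|\le x_0\|\dot u_\tau\|$. So the linearized Dirichlet problem is invertible for small $x_0$, and the implicit function theorem applies.

On the boundary, each mode satisfies $\sqrt a\,\dot u'=(\sqrt a/Q)(P-\Lambda\dot y)$, and $\sqrt{a\Lambda}/Q\to1$ as $|m|\to\infty$. By \eqref{eq:P}, the map $\dot y\mapsto P\in H^{3/2}$ has norm $O(x_0)$, apart from the contribution of the source $c\dot y$, which is compact. This gives \eqref{eq:dtn}.
\end{proof}

\section{Asymptotic to a cylinder}\label{sec:cyl}
\subsection{Necks along complex contours}
Let $\sigma=e^{-\tau}$, $v=\sigma^2/2$ and $\e=(\cos\theta,\sin\theta,0)$. A \emph{neck} is a solution $\x=x^{-1/2}\gamma$ of \eqref{eq:polar} of the form
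\begin{equation}\label{eq:neck}
\gamma=R(\tau)\big(\sigma(1+u)\e+c_u\e_3\big),\qquad c_u=\sqrt{1-\sigma^2(1+u)^2},\qquad x=v+b(\tau).
\end{equation}
Here $u(\tau,\theta)$ has only Fourier modes $|m|\ge2$, and $R$ is a rotation. We require that $R^{-1}R'$ send $\e_3$ to a horizontal vector $\sigma\beta$, and each horizontal vector $\mathbf h$ to $-\sigma\langle\beta,\mathbf h\rangle\e_3$. The round cylinder is $u=b=\beta=0$. Define $\xi$, $V$ and $\mu$ by
\[b'=-\sigma^2\xi,\qquad V=u_\tau+\langle\beta,\e\rangle+\xi,\qquad\mu=2x/\sigma.\]
The unknown is $U=(u,V)$; note that $\xi$ and $\beta$ are the low modes of $V$.

With $\e_1=c_u\e-\sigma(1+u)\e_3$ and $\e_2=\partial_\theta\e$,
\begin{align*}
\sigma^{-1}R^{-1}\gamma_\theta&=c_u^{-1}u_\theta\,\e_1+(1+u)\e_2,\\
\sigma^{-1}R^{-1}\gamma_\tau&=\big(c_u^{-1}(u_\tau-1-u)+\langle\beta,\e\rangle\big)\e_1+c_u\langle\beta,\e_2\rangle\e_2 .
\end{align*}
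Put $Y=-\langle\gamma_\tau,n\rangle/(\sigma(1+\xi))$. Then $w=-\mu Y$ and $\mu'=\mu-2\sigma(1+\xi)$, and \eqref{eq:polar} becomes
\begin{equation}\label{eq:cyl}
Y-\sigma k_\gamma=\frac{\mu^2(D_\tau Y+Y)/(1+\xi)+2\sigma\mu^3Y^3}{1+\mu^2Y^2},
\qquad D_\tau=\partial_\tau-\frac{\langle\gamma_\tau,\gamma_\theta\rangle}{\langle\gamma_\theta,\gamma_\theta\rangle}\partial_\theta .
\end{equation}
To first order, $Y=1+u-V$ and $\sigma k_\gamma=1-u-u_{\theta\theta}$.

Now let $\tau$ run along an arc $\Gamma\subset\C$ from a real point $\tau_0$ to $T$, and let all unknowns be complex. Write $\sigma_0,v_0$ for the initial values of $\sigma,v$. Prescribe $B=b(T)$, and set
\[x_B=v+B,\quad x_T=x_B(T),\quad\mu_0=\frac{2x_B}\sigma,\quad a=\mu_0^2,\quad\varkappa=\frac\mu{\mu_0}-1=\frac1{x_B}\int_\tau^T\sigma^2\xi\,d\tau .\]
Then $d\tau=-dv/(2v)$ and $d\tau/a=d(1/(4x_B))$. We call $(\Gamma,B)$ \emph{admissible} if \eqref{eq:angle} holds, $|B|\le3|x_B|$ and $|\mu_0|\le\delta$. In that case
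\[|x_B|\asymp|\sigma|^2+|B|,\qquad|\mu_0|\asymp|\sigma|+|B/\sigma|,\qquad|a'|\le C_0\delta^2,\qquad|\varkappa|\le C_0\sup|\xi| .\]
Put $JU=(u,u_\theta,u_{\theta\theta},V,\mu_0V_\theta,aV_\tau)$. Equation \eqref{eq:cyl} takes the form
\begin{equation}\label{eq:LN}
aV_\tau-V+u_{\theta\theta}+2u=\mc N .
\end{equation}
Here $\mc N$ is a convergent power series, without constant or linear terms, in $\sigma,\mu_0,\varkappa$ and $JU$ (including its low modes and their $\theta$-derivatives). Each monomial contains a component of $JU$ or is at least quadratic in $(\sigma,\mu_0)$.

The \emph{terminal data} $\zeta$ of $U$ are given by $\zeta_m=(QV_m+\Lambda u_m)(T)$ with $\Lambda=m^2-2$ for $|m|\ge2$, and by $\zeta_m=V_m(T)$ for $|m|\le1$. We use the weights
\[\fe=\exp\Big(-\frac9{10}\Re\Big(\frac1{4x_T}-\frac1{4x_B}\Big)\Big),\qquad\omega=\delta|\sigma/\sigma_0|^{7/4}+|\mu_0|^{7/4}+\delta\fe .\]
Below, $C_0$ denotes absolute constants, while $C$ and $O(\cdot)$ may depend on $\delta$ and $\sigma_0$.

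\begin{lemma}\label{lem:neck}
Let $\delta$ be a small absolute constant, $(\Gamma,B)$ admissible, and $|y|_{7/2},|\zeta|_{3/2}\le\delta$. There is a unique solution of \eqref{eq:cyl} with $\|JU\|\le C_0\delta$, $u(\tau_0)=y$ and terminal data $\zeta$. It is holomorphic in $B,y,\zeta$ and in the $C^1$ parametrization of $\Gamma$. Moreover:
\begin{enumerate}
\item $\|JU/\omega\|\le C_0$ and $|b(\tau)-B|\le C|x_T|^2+C\int_\tau^T|x_B|^2|d\tau|$.
\item If $\zeta$ is constant in $\theta$, the nonconstant part of $JU$ is $O(|\sigma|^{7/4})$.
\item Let $(\dot U,\dot b)$ solve the linearized equations on the part of $\Gamma$ from $\tau_0$ to a point $T'$, with $\dot u(\tau_0)=0$ and terminal data $\dot\zeta$ at $T'$. Then
\[\operatorname{osc}\dot b\le C_0\delta\sup|\dot b|+C_0|x_B(T')|^2|\dot\zeta|_{3/2}.\]
If also $\dot b(\tau_0)=0$, then $\|J\dot U/\fe\|\le C_0|\dot\zeta|_{3/2}/\fe(T')$.
\end{enumerate}
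\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:ode} to each mode of \eqref{eq:LN}. On the ball in question $\|\mc N\|\le C_0\delta^2$, and $\mc N$ has Lipschitz constant $C_0\delta$. The contraction principle gives the solution, and the implicit function theorem gives holomorphic dependence.

Since $\sigma^2d\tau=4x_B^2\,d(1/(4x_B))$, condition \eqref{eq:angle} gives
\begin{equation}\label{eq:layer}
\int_{\tau_0}^\tau|\sigma|^2\fe\,|d\tau|\le C_0|x_B(\tau)|^2\fe(\tau).
\end{equation}
Also $\int_\Gamma\omega\,|d\tau|\le C_0\delta$, because $|\sigma|$ decays exponentially along $\Gamma$.

(1) We have $\|\mc N/\omega\|\le C_0+C_0\delta\|JU/\omega\|$, which gives the first bound. Together with \eqref{eq:layer} it gives $|\varkappa|\le C|\mu_0|^{7/4}$, and hence $|\mc N|\le C(|\mu_0|^2+\fe)$. The mean of \eqref{eq:LN} is an equation for $a\xi'-\xi$. By the last sentence of Lemma \ref{lem:ode}, $|\xi|\le C(|\mu_0|^2+\fe)$. Now integrate $b'=-\sigma^2\xi$.

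(2) A rotation of $U$ in $\theta$ solves \eqref{eq:LN} with the same $\varkappa$ and $\zeta$. Estimate its difference from $U$ with the weight $|\sigma|^{7/4}$, and average over rotations.

(3) Keep $\mu_0$ fixed, so that $\dot\varkappa=\dot b/x_B$. The coefficient of $J\dot U$ in $\dot{\mc N}$ has norm at most $C_0\delta$, and $\|\partial_\varkappa\mc N/\omega\|\le C_0$. Lemma \ref{lem:ode} therefore gives
\[|\dot\xi|\le C_0\Big(\frac{\omega}{|x_B|}\sup|\dot b|+\frac{\fe}{\fe(T')}|\dot\zeta|_{3/2}\Big),\]
the right side being a weight. Integrating $\dot b'=-\sigma^2\dot\xi$ proves the first claim. If $\dot b(\tau_0)=0$, then $\|\dot\varkappa/\fe\|\le C_0\|J\dot U/\fe\|$ by \eqref{eq:layer}. So all of $\dot{\mc N}$ is absorbed in the estimate with weight $\fe$.
\end{proof}

Let $W$ be the Gaussian area of the neck and $N=w(\tau_0,\cdot)\in H^{5/2}$ its initial slope. They do not depend on $R(\tau_0)$.

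The quantities $W$, $N$ and $b(\tau_0)$ are unchanged by a smooth homotopy of admissible arcs with fixed endpoints. Indeed, they are holomorphic functions of the parametrization $\tau(\cdot)$ and are invariant under real reparametrization. So their differentials vanish on $\phi\,d\tau/dt$ for each real function $\phi(t)$ vanishing at the endpoints. By complex linearity the same holds for complex $\phi$, and this covers all variations.

\subsection{The opening of a neck}
Fix $\sigma_0$ with $v_0\le\delta^3$, and let $X_1\ll v_0$. Let $\mc D$ be the set of $(B,X)\in\C^2$ with
\begin{gather*}
0<|X|<X_1,\qquad|\arg X|<\tfrac1{20},\qquad|B|<\tfrac32|X|,\\
|\arg(X-B)|<\tfrac\pi2+\tfrac1{30},\qquad|X|^2<\delta^3|X-B| .
\end{gather*}
For $(B,X)\in\mc D$ put $v_T=X-B$, and choose $\chi\in[-\frac1{10},\frac1{10}]$ with $|\arg v_T-\chi|\le\frac\pi2-\frac1{40}$. We use the arc
\[v=v_T+(v_0-v_T)\,t\,(1+i\chi(1-t)),\qquad t\text{ decreasing from }1\text{ to }0.\]
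It is admissible, for the following reasons. The arguments of $-dv$ and $x_B$ are at most $\frac19$ in size, and $|x_B|\ge|X|$. For small $t$, both $-dv$ and $v-v_T$ have argument close to $\chi$; for the remaining $t$, $|\arg v|\le\frac19$ if $X_1$ is small. This gives \eqref{eq:angle}. Finally $|v|\asymp|v_T|+v_0t$, so $|a|\le C_0\delta^3$.

The allowed $\chi$ form an interval. Hence $b_0:=b(\tau_0)$, $W$ and $N$ are well defined holomorphic functions of $(B,y,v_T,\zeta)$, and they are real for real data. The construction also works when the constants defining $\mc D$ are slightly relaxed. We use this freedom in Cauchy estimates, and we decrease $X_1$ when needed. Estimates are asserted for $|y|_{7/2},|\zeta|_{3/2}\le\delta/2$.

\begin{lemma}\label{lem:b0}
On $\mc D$ we have $|\partial_Bb_0-1|\le C_0\delta$ and $|v_T\partial_{v_T}b_0|+|\partial_\zeta b_0|\le C|X|^2$. There are holomorphic functions $\Pi_0(y),\Pi_1(y)$, real for real $y$, with $|\Pi_1-1|\le C_0\delta$ and
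\begin{equation}\label{eq:b0}
b_0=\Pi_0(y)+B\,\Pi_1(y)+O\big(|X|^2\,\big|\log|X|\big|\big).
\end{equation}
\end{lemma}
\begin{proof}
The bounds in $B$ and $\zeta$ follow from Lemma \ref{lem:neck}(3) with $T'=T$. (Varying $B$ changes $Q(T)$, which contributes $|\dot\zeta|_{3/2}\le C_0\delta|\dot B/X|$.) To vary $T$, deform $\Gamma$ only after a point $T'$ at a small fixed distance from $T$. The endpoint can move in a disk of fixed radius. By Lemma \ref{lem:neck}(1) and Cauchy's estimate, $|\dot b(T')|\le C|X|^2$ and the terminal data at $T'$ have bounded derivative. So Lemma \ref{lem:neck}(3) applies again.

Next take $X$ real, $\zeta=0$ and $|B|\le X/2$, and expand $b_0=\sum_n\pi_n(y,X)B^n$. Since $|\partial_Xb_0|\le CX$, we have $|\partial_X\pi_n|\le C2^nX^{1-n}$. Integrating from $0$ for $n\le1$, and from $X_1$ for $n\ge2$, we find
\[\pi_0=\Pi_0+O(X^2),\quad\pi_1=\Pi_1+O(X),\quad\pi_2=O(\log X),\quad|\pi_n|\le C2^nX^{2-n}\ \ (n\ge3).\]
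This proves \eqref{eq:b0} for real $X\ge4|B|$. In general, fix $B$, move $\zeta$ to $0$, and move $X$ horizontally and then vertically to $10|X|$. On this path $\int|dv_T/v_T|\le C|\log|X||$, because $|v_T|\ge|X|^2$. The derivative bounds now give \eqref{eq:b0}.
\end{proof}

The \emph{opening} of a neck is
\[\eps=\frac{b_0-\Pi_0(y)}{\Pi_1(y)} .\]
The pair $(\eps,y)$ determines the inner boundary curve up to rotation. Given $(\eps,X)\in\mc D$, put $v_T=X-\eps$. By Lemma \ref{lem:b0}, exactly one $B$ near $\eps$ produces the opening $\eps$. \emph{From now on $B$, $W$ and $N$ are regarded as functions of $(\eps,y,X,\zeta)$.} When $\zeta$ is omitted it is zero. Lemma \ref{lem:b0} gives
\begin{equation}\label{eq:B}
B=\eps+O(X^2\log|X|),\qquad\frac1{x_T}=\frac1X+O(\log|X|),\qquad|v_T\partial_XB|+|\partial_\zeta B|\le C|X|^2 .
\end{equation}

\begin{lemma}\label{lem:forget}
The functions $W$ and $N$ are bounded on $\mc D$, and
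\[|\partial_XN|+|\partial_\zeta N|\le C|e^{-1/(5X)}|,\qquad|\partial_XW|+|\partial_\zeta W|\le|X|^{-C}|e^{-1/(4X)}| .\]
\end{lemma}
\begin{proof}
Boundedness is clear, since $\Re(1/x)\ge1/(2|x|)$ along the neck. Variations of $X$ and $\zeta$ fix the inner boundary curve. For $N$, use the last claim of Lemma \ref{lem:neck}(3), with $T'$ as in the preceding proof and so close to $T$ that $\Re(1/x_B(T'))\ge0.99\Re(1/x_T)$. The derivative of $W$ is the form \eqref{eq:alpha} at $T$. Its coefficients are at most $|X|^{-C}|e^{-1/(4x_T)}|$ by Cauchy's estimate.
\end{proof}

\subsection{The cylindrical parts of $\Sigma_i$}
An annulus in a self-shrinker is \emph{$\eta$-round} if, near each sphere $|\x|=r$ that it meets, $r\ge1/\eta$ and it is a graph of $C^{10}$ norm at most $\eta$ over a piece of length $2$ of a cylinder of radius $\sqrt2$ whose axis passes through $0$.

For small $\eta$, such an annulus is a real neck with $\|JU\|+\sup|b/v|\le C_0\eta$. To see this, choose the axis and $\sigma$ on each sphere so that the modes $|m|\le1$ of $u$ vanish. Then $u$ and $b/v$ are of size $C_0\eta$, with their derivatives. Since $w=-2H/|\x^\top|$, the same is true of $Y-1$. Now $Y=\sigma\langle\gamma_x,n\rangle$ is the image of
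\[\sigma\sigma_x+\sigma\langle R^{-1}R_x\e_3,\e\rangle+\sigma^2u_x\]
under a linear map within $C_0\eta$ of the identity. Separating modes, we see that $\sigma$ is monotone and that $V$ and $\partial_rV$ are of size $C_0\eta$ in $C^4$. Finally, $a\partial_\tau$ is comparable to $r^{-1}\partial_r$.

Fix $\eta\ll\delta$. Choose $\sigma_0$ so small that all cylindrical ends of $\Sigma$ are $\eta/2$-round where $\sigma\le2\sigma_0$. Each of them is an infinite neck with initial data $y_*$ and frame $R_*$. Letting $T\to\infty$ in \eqref{eq:b0} shows that its opening is $0$. For large $i$, the nearby curve $\{\sigma=\sigma_0\}$ of $\Sigma_i$ has data $(\eps_i,y_i)\to(0,y_*)$.

\begin{lemma}\label{lem:actual}
Let $X_i>0$, $X_i\to0$ and $\eps_i/X_i\to0$. For large $i$, $\Sigma_i$ contains the neck with data $(\eps_i,y_i,X_i,\zeta_i)$ for some $|\zeta_i|_{3/2}\le\delta/4$. If $\eps_i=0$ and $i$ is large, this neck extends to an $\eta$-round cylindrical end. The axes of these ends converge to that of $\Sigma$.
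\end{lemma}
\begin{proof}
It suffices to show that $\Sigma_i$ stays $\eta$-round until $v=X_i-\eps_i$. Suppose that, along a subsequence, the maximal $\eta$-round annulus stops earlier, at $\tau=T_i$. Smooth convergence forces $T_i\to\infty$. By \eqref{eq:b0}, $b(T_i)=\eps_i+o(v(T_i))=o(v(T_i))$. By Lemma \ref{lem:neck}(1), $JU$ and $b/v$ tend to $0$ near $\tau=T_i-1$.

Let $\mathbf p_i$ be the point of the axis with $|\mathbf p_i|=r(T_i-1)$. Then pieces of $\Sigma_i-\mathbf p_i$ converge to a round cylinder of radius $\sqrt2$. By Theorem \ref{thm:known}(3), the limit measure has no other mass. So any limit of the flows $\sqrt{-t}\,\Sigma_i-\mathbf p_i$ starts at $t=-1$ from the multiplicity one cylinder. It is unit regular by \cite{Whi}, hence it is the shrinking cylinder, and the convergence is smooth for $-1<t<0$. Thus $\Sigma_i$ is $o(1)$-round for $2|\mathbf p_i|\le|\x|\le4|\mathbf p_i|$. Since $r(T_i)/|\mathbf p_i|\to e$, this contradicts the maximality of $T_i$.

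If $\eps_i=0$, the same argument shows that $T_i=\infty$ for large $i$. Then \eqref{eq:b0} and Lemma \ref{lem:neck}(1) give $b/v\to0$ and $JU=O(\sigma^{7/4})$. So $R\e_3$ converges at the rate $O(\sigma^{11/4})=o(1/r)$, uniformly in $i$. This proves the last two claims.
\end{proof}

\subsection{Passing the tip}
Put $\psi=10^{-3}$ and $\vartheta=\frac\pi2+10^{-2}$. For a small fixed $\kappa>0$ and $|\arg\eps|\le2\psi$, set
\[X^\pm(\eps)=\eps(1+\kappa e^{\pm i\vartheta}).\]
The corresponding necks pass the tip $x=\eps$ on opposite sides.

\begin{proposition}\label{prop:jump}
There are a constant $A_*\neq0$ and a holomorphic function $\mathfrak h(\eps,y)=O(\log|\eps|)$, real for real $(\eps,y)$, such that for small $\eps$ with $|\arg\eps|\le2\psi$,
\[\Big|\frac{W(\eps,y,X^+)-W(\eps,y,X^-)}{A_*\exp(-\frac1{4\eps}+\mathfrak h(\eps,y))}-1\Big|\le\frac1{10}.\]
\end{proposition}
\begin{proof}
Fix $(\eps,y)$ and $R(\tau_0)$. Let $\zeta$ be constant in $\theta$, so that $\zeta=\xi(T)$. Define $s$ by $v_T=2\eps^2s$, and put
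\[Z=1/x_T,\qquad\varrho=1/\mu(T)=\eps Z\sqrt s .\]
Let $\xi_\pm$ be the functions of Lemma \ref{lem:stokes} and $s_*$ a large real number. The points $X^\pm$ correspond to $s_\pm=\kappa e^{\pm i\vartheta}/(2\eps)$. Join $(s,\zeta)=(s_-,0)$ to $(s_+,0)$ as follows. Move $\zeta$ to $\xi_-(s_-)$. Follow $\zeta=\xi_-(s)$ over the segment $[s_-,s_*]$. Move $\zeta$ linearly to $\xi_+(s_*)$. Follow $\zeta=\xi_+(s)$ over $[s_*,s_+]$. Finally move $\zeta$ to $0$. This path stays in $\mc D$, and the difference to be estimated is the integral over it of the form \eqref{eq:alpha} at $T$.

\smallskip
\noindent{\bf Step 1:} {\em The form $\alpha$.}
By \eqref{eq:B},
\begin{equation}\label{eq:Z}
\partial_sZ=-2(\eps Z)^2+O(1/s),\qquad\partial_\zeta Z=O(1),
\end{equation}
with constants independent of $s_*$. Let $Z_*$ be the value of $Z$ at $(s_*,0)$. The segments from $s_*$ point strictly into the left half-plane. So for small $\kappa$ and large $s_*$,
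\begin{equation}\label{eq:decay}
\Re(Z-Z_*)\ge c|s-s_*|-C\quad\text{on the path, with }c>0.
\end{equation}
By Lemma \ref{lem:neck}(2), at $T$ we have $u,u_\theta=O(\sigma^{7/4})$ and
\[w=w_0(1+O(\sigma^{7/4})),\qquad w_0=-\frac1{\varrho(1+\zeta)} .\]
Cauchy's estimate gives $|dR(T)|\le C(|ds/s|+|d\zeta|)$. A rotation field has zero flux through a round circle, so $dR(T)$ enters \eqref{eq:alpha} only multiplied by $O(\sigma^{7/4})$. Put $h=\varrho(1+w_0^2)^{-1/2}$. Using $r^2=Z$ and $\sigma=2\varrho/Z$, we obtain
\[\alpha=\frac{8\pi}Ze^{-Z/4}\Big(\tfrac14h\,dZ+w_0h\,d\varrho+O(|\varrho||\sigma|^{3/4})(|ds|+|d\zeta|)\Big).\]

\noindent{\bf Step 2:} {\em The limit.}
Take any sequence $(\eps,y)$ with $\eps\to0$. By \eqref{eq:Z} and Montel's theorem, along a subsequence $(Z-Z_*)/4$ converges locally uniformly to a function $z(s,\zeta)$, and $\varrho\to\sqrt s$. By \eqref{eq:decay} and dominated convergence,
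\[\frac{Z_*e^{Z_*/4}}{8\pi}\int\alpha\longrightarrow\int e^{-z}(h\,dz+w_0h\,d\varrho).\]
On the two unbounded pieces $dh=-w_0h\,d\varrho$ by Lemma \ref{lem:stokes}, so there the integrand is $-d(e^{-z}h)$. On the middle piece $d\varrho=0$, and the integrand is $-d(e^{-z}h)+e^{-z}dh$. Hence the limit equals
\[\int_{\xi_-(s_*)}^{\xi_+(s_*)}e^{-z(s_*,\zeta)}\,\partial_\zeta h\,d\zeta=s_*^{-1/2}\big(\xi_+(s_*)-\xi_-(s_*)\big)\big(1+O(1/s_*)\big).\]
Here we used $\zeta=O(1/s_*)$ and $z(s_*,\zeta)=O(\zeta)$.

Fix $s_*$ so that the relative error is below $\frac1{20}$. The proposition follows with
\[A_*=8\pi s_*^{-1/2}(\xi_+(s_*)-\xi_-(s_*)),\qquad\mathfrak h=\tfrac14(\eps^{-1}-Z_*)-\log Z_* .\]
Indeed, $A_*\ne0$ by Lemma \ref{lem:stokes}, $\mathfrak h=O(\log|\eps|)$ by \eqref{eq:B}, and $Z_*$ is positive for real data.
\end{proof}

\section{Matching the core with the ends}\label{sec:match}
\subsection{Reduction to finite dimensions}
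Remove from $\Sigma$ the ends described in Sections \ref{sec:cone} and \ref{sec:cyl}, and let $K$ be the compact remainder. Index the cylindrical ends by $j$.

Using a partition of unity, choose maps $\Phi(\cdot\,;t,\mathbf c):K\to\C^3$, smooth on $K$ and holomorphic in $t\in\C$ and $\mathbf c=(b_j,\phi_j)_j$, with the following properties. They are real for real parameters. For $t=0$ and the parameters of $\Sigma$, $\Phi$ is the inclusion and $\partial_t\Phi$ is transverse to $\Sigma$. On $\partial K$, $\Phi$ is the inner boundary curve of the end with data $y_*\pm t$, the sign depending on the end. For a cylindrical end we also take $b_0=b_j$ and $R(\tau_0)=R_*\exp\phi_j$, where $\phi_j$ is an infinitesimal rotation about a horizontal axis.

Our parameters are $p=(\eps,p')$, where $\eps=(\eps_j)$, $p'=(f,(\phi_j))$, and $f\in H^4(K)$ has no modes $|m|\le1$ on the cylindrical boundary circles. They determine the data $y=y_*\pm f|_{\partial K}$ of each end, the numbers $b_j=\Pi_0(y_j)+\eps_j\Pi_1(y_j)$, and the core $K_p=\Phi(\cdot\,;f,\mathbf c)$. For large $i$, $\Sigma_i$ contains $K_{p_i}$, with $p_i$ real and $p_i\to0$.

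Suppose $(\eps_j,X)\in\mc D$ for all $j$. Attach to $K_p$ the conical ends of Proposition \ref{prop:cone} and the necks with data $(\eps_j,y_j,X,\zeta_j)$. Let $\mc F(p,X,\zeta)$ be the total Gaussian area. Let
\[\mc E(p,X,\zeta)\in H^2(K)\times H^{5/2}(\partial K)\]
consist of $H-\frac12\langle\x,\nu\rangle$ on $K_p$ and the jump of the slope across $\partial K_p$. By the first variation formula,
\begin{equation}\label{eq:dF}
\|d_p\mc F\|\le C\|\mc E\|+|X|^{-C}|e^{-1/(4X)}| .
\end{equation}
Move $X$ horizontally and then vertically to $X'=|X|^{1/2}$, and move $\zeta$ to $0$. By Lemma \ref{lem:forget}, $\mc E$ changes by $O(e^{-c/X'})$. The map $\mc E(\cdot,X')$ is bounded and holomorphic for $|\eps_j|<X'/2$. Hence $\mc E_\infty(p')=\lim_{X\to0}\mc E(0,p',X)$ exists, and
\begin{equation}\label{eq:Einf}
\mc E(\eps,p',X,\zeta)=\mc E_\infty(p')+O(|X|^{1/2})
\end{equation}
on a fixed ball of $p'$. Since $\Sigma$ is a solution, $\mc E_\infty(0)=0$.

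\begin{lemma}
The operator $d\mc E_\infty(0)$ is Fredholm.
\end{lemma}
\begin{proof}
Formula \eqref{eq:dtn} also holds at each cylindrical end. Indeed, at $\eps=0$ we have $\dot B=o(X)$ by \eqref{eq:B}, so \eqref{eq:P} gives $|P(\tau_0)|_{3/2}\le C_0\delta|\dot y|_{7/2}$ uniformly as $X\to0$. Along each boundary circle, the metric of $\Sigma$ is a multiple of $a^{-1}d\tau^2+d\theta^2$ up to a small relative error.

We work modulo compact operators. The first component of $d\mc E_\infty(0)$ is then $1-\Delta_\Sigma$, applied to the normal displacement. The variation of the slope is $1+w^2$ times the conormal derivative of that displacement. The Dirichlet-to-Neumann map of $1-\Delta_\Sigma$ on $K$ is the square root of the boundary Laplacian. So, after solving the Dirichlet problem and multiplying by nonvanishing smooth functions, we are left with $2|\partial_\theta|:H^{7/2}\to H^{5/2}$ plus an operator of small norm. This is Fredholm. Finitely many parameters and constraints do not affect the conclusion.
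\end{proof}

Write $p'=(z,p'')$, where $z$ is a coordinate on the kernel, and let $\mc P$ be a real projection onto the range. By \eqref{eq:Einf}, Cauchy's estimate and the contraction principle, the equation $\mc P\mc E=0$ has a unique small solution $p''(q,X,\zeta)$, where $q=(\eps,z)$. Here $z$ ranges over a fixed ball, and $p''=O(|z|+|X|^{1/2})$. Let $E(q,X,\zeta)=(1-\mc P)\mc E$ at this solution. This map has finitely many components, and Lemma \ref{lem:forget} gives
\begin{equation}\label{eq:dE}
|\partial_{X,\zeta}\,p''|+|\partial_{X,\zeta}E|\le C|e^{-1/(5X)}| .
\end{equation}
So the Taylor coefficients of $E(\cdot,X)$ in $\eps$ converge as $X\downarrow0$. They define a real formal series
\[\widehat E(q)=\sum_{\iota}E_\iota(z)\eps^\iota,\]
whose coefficients are analytic on a common ball. Let $\widehat E_n$ be the sum over $|\iota|<n$. Passing from $X$ to $X'=|X|^{1/2}$ as above, we obtain
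\begin{equation}\label{eq:asym}
E(q,X,\zeta)=\widehat E_n(q)+O(|X|^{n/2})\qquad\text{for every }n.
\end{equation}
By Cauchy's estimate, \eqref{eq:asym} may be differentiated in $q$, at the cost of $|X|^{-2}$ per derivative.

\subsection{Formal curves do not open the ends}
\begin{proposition}[cf.\ \cite{OAI}]\label{prop:arc}
Let $q(t)=(\eps(t),z(t))$ be a real formal curve with $q(0)=0$ and $\widehat E(q(t))=0$. Then $\eps(t)=0$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{lem:curve} we may assume that the coordinates split as $q=(q^1,q^2)$, that $q^2(t)$ is a polynomial, and that $q^1(t)$ solves a square system $A(q)=0$ with $\det\partial A/\partial q^1\ne0$ along the curve. The components of $A$ are polynomials in $q$ and in the derivatives of $\widehat E$. After scaling $t$ and renumbering,
\[\eps_j(t)=\theta_j\eps_*+O(t^{k+1}),\qquad\eps_*=\pm t^k,\qquad\theta_1=1,\quad\theta_j\in[-1,1].\]

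\noindent{\bf Step 1:} {\em Realizing the curve.}
Put $d=\psi^2/10$. Let $\Omega$ be the set of $(t,X)$ with $t\ne0$ small and complex, $|\arg X|\le2\psi$, and $1+d\le|X|/|t|^k\le5$. On $\Omega$, the pairs $(\theta_j\eps_*,X)$ lie in $\mc D$ at distance at least $c|t|^k$ from its boundary.

Define $A(q;X)$ by using $E(\cdot,X)$ in place of $\widehat E$. Let $q_M$ be the Taylor polynomial of the curve of degree $M$, and let $m$ be the order of the determinant. By \eqref{eq:asym}, $A(q_M(t);X)=O(t^M)$, the inverse of $\partial A/\partial q^1$ is $O(t^{-m})$, and the second derivatives of $A$ are bounded. For large $M$, the contraction principle gives a unique solution $q(t,X)$ of $A(q;X)=0$, $q^2=q^2(t)$, within $|t|^{M/2}$ of $q_M(t)$. It equals $q_M(t)+O(t^{M-m})$.

By uniqueness, $q(t,X)$ is holomorphic on $\Omega$ and is asymptotic to the formal curve to all orders. Let $p(t,X)$ be the corresponding parameter, and put
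\[E(t,X)=E(q(t,X),X),\qquad G(t,X)=\mc F(p(t,X),X).\]
Then $E(t,X)=O(t^n)$ for every $n$, and \eqref{eq:dE} gives
\begin{equation}\label{eq:dp}
|\partial_Xp(t,X)|+|\partial_XE(t,X)|\le|X|^{-C}|e^{-1/(5X)}| .
\end{equation}

\noindent{\bf Step 2:} {\em The area is almost constant.}
Let $X$ be real. By \eqref{eq:dp} and Lemma \ref{lem:laurent},
\begin{equation}\label{eq:Esmall}
|E(t,X)|\le X^{-C}e^{-1/(5X)}\qquad\text{for }1+2d\le X/|t|^k\le4 .
\end{equation}
On this set, \eqref{eq:dF}, \eqref{eq:dp} and Lemma \ref{lem:forget} give $|\partial_XG|\le X^{-C}e^{-1/(4X)}$, and $\partial_tG=O(X^n)$ for every $n$. So $G$ tends to a constant $G_0$ faster than any power of $X$. By Lemma \ref{lem:laurent} again,
\begin{equation}\label{eq:Gsmall}
|G(t,X_t)-G_0|\le X_t^{-C}e^{-1/(4X_t)},\qquad X_t:=(1+3d)|t|^k .
\end{equation}

\noindent{\bf Step 3:} {\em An upper bound for the jump.}
Restrict $t$ to one of the sectors where $|\arg\eps_*|\le\psi$, and use $D=1/\eps_*$ as a coordinate on it. Put $p(t)=p(t,\frac{11}{10}\eps_*)$, and let $(\eps_j,y_j)$ now denote the data of $p(t)$. Fix $\theta_0\in(\frac34,1)$ larger than every $\theta_j\neq1$. Set
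\[X_j^\pm=X^\pm(\eps_j)\ \text{ if }\theta_j=1,\qquad X_j^\pm=\theta_0\eps_*\ \text{ if }\theta_j<1 .\]
Let $G_\pm(t)$ be the total Gaussian area for the parameter $p(t)$, with the $j$-th neck cut at $X_j^\pm$, minus $G_0$. These functions are bounded and holomorphic. We claim that
\begin{equation}\label{eq:ray}
e^{D/4}G_\pm=O(e^{-c|D|})\qquad\text{on the ray }\arg\eps_*=\mp\psi .
\end{equation}

We treat $G_+$; the other case is symmetric. On its ray, both $X_j^+$ and $X_t$ lie in the disk $\{\Re(1/X)\ge\Re D+c|D|\}$. This uses $(1+3d)\cos\psi<1$, $\theta_0<1$ and $\cos(\vartheta+\psi)<0$. Also $(\eps_j,X)\in\mc D$ for all $X$ on the segment joining the two points. Indeed, if $\theta_j=1$ then $X-\eps_j$ has argument in $(0,\vartheta)$ at both endpoints, and if $\theta_j<1$ it has positive real part at both. Lemma \ref{lem:forget} now gives
\[G_+=\mc F(p(t),X_t)-G_0+O(|e^{-D/4}|e^{-c|D|}).\]
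By \eqref{eq:dp}, \eqref{eq:dF} and \eqref{eq:Esmall}, both $p(t)-p(t,X_t)$ and $d_p\mc F(p(t,X_t),X_t)$ are $O(e^{-0.17|D|})$. The second derivatives of $\mc F$ are at most $|D|^C$. Taylor's formula therefore gives
\[\mc F(p(t),X_t)=G(t,X_t)+O(e^{-|D|/3}).\]
With \eqref{eq:Gsmall}, this proves \eqref{eq:ray}.

Consider the jump
\[\mc J=G_+-G_-=\sum_{\theta_j=1}\big(W(\eps_j,y_j,X^+_j)-W(\eps_j,y_j,X^-_j)\big).\]
By Proposition \ref{prop:jump}, $|e^{D/4}\mc J|\le e^{o(|D|)}$. So each function $e^{D/4}G_\pm$ is of exponential type, decays exponentially on one side of the sector, and grows subexponentially on the other. By the Phragm\'en--Lindel\"of principle, both decay exponentially on the bisector. Hence
\begin{equation}\label{eq:upper}
|\mc J|\le e^{-D/4-cD}\qquad\text{for large real }D.
\end{equation}

\noindent{\bf Step 4:} {\em A lower bound for the jump.}
Let $D$ be real and $\theta_j=1$. Then $\eps_j/\eps_*=1+O(t)$, and $y_j$ is within $O(|t|^{1/2})$ of its real limit. By Cauchy's estimate and the reality of $\mathfrak h$, $\Im\mathfrak h(\eps_j,y_j)\to0$. The Laurent expansion of $1/\eps_j$ in $t$ has real coefficients. So on our ray,
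\[\Im\frac1{4\eps_j}=\varphi_j(1/|t|)+o(1),\]
where $\varphi_j$ is a real polynomial \emph{without constant term}. By Lemma \ref{lem:weyl}, all these phases tend to $0$ modulo $2\pi$ along some sequence $t\to0$. Along it, Proposition \ref{prop:jump} gives
\[\Re(\mc J/A_*)\ge\tfrac12\sum_{\theta_j=1}\big|e^{-1/(4\eps_j)+\mathfrak h(\eps_j,y_j)}\big|=e^{-D/4+o(D)} .\]
This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
We need two facts about power series.
\begin{itemize}
\item \emph{Real Nullstellensatz} (\cite[Chapter IV]{Rui}, \cite{AS}). If $f\in\R[[q]]$ vanishes on every real formal curve through $0$ on which an ideal $I$ vanishes, then $f^{2l}+\sum s_m^2\in I$ for some $l\ge1$ and finitely many $s_m\in\R[[q]]$.
\item \emph{Artin approximation} \cite{Art}. A polynomial equation whose coefficients are convergent real power series has a convergent solution if it has a formal one.
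\end{itemize}

By Proposition \ref{prop:arc}, the first fact applies to $f=\sum\eps_j^2$ and the ideal generated by the components of $\widehat E$. Fix $n>16l$. Since $\widehat E-\widehat E_n$ has order at least $n$ in $\eps$, we get an identity
\[|\eps|^{4l}+\sum_ms_m^2=\langle S,\widehat E_n\rangle+\sum_{|\iota|=n}S_\iota\eps^\iota\]
with formal $s_m,S,S_\iota$. By the second fact they can be taken convergent. Therefore
\begin{equation}\label{eq:loj}
|\eps|^{4l}\le C|\widehat E_n(q)|\qquad\text{for small real }q.
\end{equation}

Let $q_i=(\eps^i,z_i)$ be the coordinates of $p_i$. Suppose $\eps^i\neq0$ along a subsequence, and put $X_i=|\eps^i|^{1/2}$. By Lemmas \ref{lem:coneconv} and \ref{lem:actual}, $\mc E(p_i,X_i,\zeta_i)=0$ for some $\zeta_i$, and so $E(q_i,X_i,\zeta_i)=0$. Then \eqref{eq:asym} gives $|\widehat E_n(q_i)|\le C|\eps^i|^{n/4}$, which contradicts \eqref{eq:loj}.

Hence $\eps^i=0$ for all large $i$. By the same two lemmas, each boundary circle of $K_{p_i}$ bounds an end of $\Sigma_i$ of the same type as the corresponding end of $\Sigma$. Since $\Sigma_i$ is connected, it is the union of $K_{p_i}$ and these ends. This proves part (1) of Theorem \ref{main}, the convergence of the links and axes, and the curvature bound.

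As $X\to0$, the value of $\mc F$ at the solution of $\mc P\mc E=0$ with $q=(0,z)$ converges to an analytic function $G_\infty(z)$, independent of $\zeta$. By \eqref{eq:dF}, $|dG_\infty|\le C|E_0|$. For large $i$ we have $E_0(z_i)=0$ and $F(\Sigma_i)=G_\infty(z_i)$. An analytic function is locally constant on its critical set, so $F(\Sigma_i)=G_\infty(0)=F(\Sigma)$. This proves part (2).

Finally, the sequence $\Sigma_i$ was arbitrary. So $\Sigma'\mapsto z$ maps a neighborhood of $\Sigma$ in $\mc M(g)$ continuously into the analytic set $\{E_0=0\}$. The map is injective, since $z$ determines the core and self-shrinkers are analytic. Conversely, let $z$ be a small real zero of $E_0$. Letting $X\to0$ along a subsequence, we get a core and complete ends whose slopes match. Their union is a $C^1$ weak solution, hence smooth. As $z\to0$, every limit of these surfaces contains $K$, so they converge to $\Sigma$. Their ends stay in disjoint cones, so for small $z$ they are embedded and belong to $\mc M(g)$. This gives a continuous inverse. \qed

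\appendix
\section{The translator equation at complex infinity}\label{app:bowl}
The slope $\mathsf p(\varrho)$ of a rotationally symmetric translator satisfies $\mathsf p'=(1+\mathsf p^2)(1-\mathsf p/\varrho)$; see \cite{CSS}. With $s=\varrho^2$ and $\mathsf p=\varrho(1+\xi)$, this reads
\begin{equation}\label{eq:xi}
\frac{d\xi}{ds}+\frac\xi2=\Psi(s,\xi):=-\frac{1+2\xi}{2s}-\xi^2-\frac{\xi^3}2 .
\end{equation}
The nonvanishing of the following Stokes difference is also proved in \cite{OAI}.

\begin{lemma}\label{lem:stokes}
For large $M$, equation \eqref{eq:xi} has holomorphic solutions $\xi_\pm=O(1/s)$ on the half-planes $H_\pm=\{\Re(se^{\mp i\pi/3})>M\}$. They differ at every point of $H_+\cap H_-$. For each of them, the functions $w_0=-1/\mathsf p$ and $h=\varrho(1+w_0^2)^{-1/2}$ satisfy $dh/d\varrho=-w_0h$.
\end{lemma}
\begin{proof}
The last identity is the equation for $\mathsf p$ rewritten. Let $H_0=\{\Re s<-M\}$. On $H_\pm$ and $H_0$ solve
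\[\xi(s)=-\int_s^\infty e^{(s'-s)/2}\,\Psi(s',\xi(s'))\,ds',\]
integrating in the directions $e^{\pm3\pi i/4}$ and $-1$ respectively. These rays stay in their half-planes, and $|s'|\ge c|s|$ on them. So for large $M$ the right side is a contraction on a ball $\{|\xi|\le C/|s|\}$. This gives solutions $\xi_\pm$ and $\xi_0$.

The difference $f$ of two of these solutions satisfies $f'=(-\frac12+O(1/s))f$. Unless it vanishes identically, it vanishes nowhere and is unbounded in the directions $e^{\pm3\pi i/4}$. Hence $\xi_\pm=\xi_0$ on $H_\pm\cap H_0$.

Suppose $\xi_+=\xi_-$ at some point. Then the three solutions glue to one function holomorphic at $s=\infty$. So $h=\varrho-\sum_{n\ge1}c_n\varrho^{1-2n}$, with a convergent series. But $h'^2+h^2=\varrho^2$, that is,
\[2\sum c_n\varrho^{2-2n}=\Big(\sum c_n\varrho^{1-2n}\Big)^2+\Big(1+\sum(2n-1)c_n\varrho^{-2n}\Big)^2 .\]
Thus $c_1=\frac12$, and by induction all $c_n$ are positive and $c_{n+1}\ge(2n-1)c_n$. The series diverges, a contradiction.
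\end{proof}

\section{Formal curves, Laurent series and phases}\label{app:series}
\begin{lemma}\label{lem:curve}
Let $\mc A\subset\R[[q]]$ be a subalgebra containing the coordinates and closed under differentiation. Let $\gamma(t)$ be a real formal curve through $0$, and $I=\{f\in\mc A:f\circ\gamma=0\}$. There are a splitting $q=(q^1,q^2)$ with $q^1\in\R^r$, and elements $A_1,\dots,A_r\in I$, with the following property. The curve $\gamma$ can be approximated to any order by real formal curves on which $I$ vanishes, $q^2$ is a polynomial, and $\det\partial A/\partial q^1\neq0$.
\end{lemma}
\begin{proof}
Choose $r$ maximal such that, for some $A_1,\dots,A_r\in I$ and some splitting, $\Delta=\det\partial A/\partial q^1\notin I$. (If $r=0$, put $\Delta=1$.) For each coordinate $q_l$ of $q^2$, let $D_lf=\det\partial(A,f)/\partial(q^1,q_l)$. By maximality, $D_lI\subset I$.

Let $m$ be the order of $\Delta\circ\gamma$, and let $M>2m$. Write $\gamma^2$ as a polynomial plus $t^Mh(t)$, and put $q^2(t,s)=\gamma^2-st^Mh$. Substitute $q^1=\gamma^1+t^{M-m}\eta$ in $A(q)=0$, and multiply by $t^{m-M}(\partial A/\partial q^1)(\gamma)^{-1}$. The equation becomes
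\[\eta+c(t,s)+t^{M-2m}\mc R(t,s,\eta)=0 .\]
It has a unique solution with entries in $\R[s][[t]]$, and $q(t,0)=\gamma(t)$.

By Cramer's rule, for every $f\in I$,
\[(\Delta\circ q)\,\partial_s(f\circ q)=\sum_l(D_lf\circ q)\,\partial_sq_l .\]
Let $n$ be the least order in $t$ of $f\circ q$ over $f\in I$. Since $f\circ q$ vanishes at $s=0$, it has the same order as $\partial_s(f\circ q)$. So $m+n\ge n+M$, which forces $n=\infty$. The curve $q(t,1)$ is as required.
\end{proof}

\begin{lemma}\label{lem:laurent}
For small $X>0$, let $f(t,X)$ be holomorphic in $t$ on $\{c_1\le X/|t|^k\le c_2\}$ and $C^1$ in $X$. Suppose that $|\partial_Xf|\le X^{-C}e^{-\theta/X}$ with $\theta>0$, and that $f=O(X^n)$ for every $n$. Then $|f|\le C'X^{-C}e^{-\theta/X}$ when $X/|t|^k$ lies in a compact subset of $(c_1,c_2)$.
\end{lemma}
\begin{proof}
Write $f=\sum_{n\in\mathbb Z}f_n(X)t^n$ for $X\le X_1<1$, and put $m_n(X)=X^{-C-n/k}e^{-\theta/X}$. If the circle $|t|=\rho X^{1/k}$ lies in the annulus, Cauchy's estimate gives $|f_n'|\le\rho^{-n}m_n$. Also $f_n\to0$ as $X\to0$.

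For given $X$, the function $m_n$ is increasing on $(0,X]$ or decreasing on $[X,X_1]$. In the first case integrate from $0$. In the second integrate from $X_1$, using $|f_n(X_1)|\le C'\rho^{-n}m_n(X_1)$. Either way $|f_n(X)|\le C'\rho^{-n}m_n(X)$, uniformly in $n$. Sum the series, using the outer circle for $n\ge0$ and the inner circle for $n<0$.
\end{proof}

\begin{lemma}\label{lem:weyl}
If finitely many real polynomials $\varphi_j$ vanish at $0$, then $e^{i\varphi_j(s)}\to1$ for all $j$ along some sequence $s\to\infty$.
\end{lemma}
\begin{proof}
The $\varphi_j$ generate a free abelian group, with basis $\psi_1,\dots,\psi_n$. Each nonzero element $\varphi$ of this group is nonconstant, so the mean of $e^{i\varphi}$ over $[0,S]$ tends to $0$. By Weyl's criterion, $(\psi_1,\dots,\psi_n)$ is equidistributed modulo $2\pi$. It therefore returns to every neighborhood of $0$ for arbitrarily large $s$.
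\end{proof}

\end{document}
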